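\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\bk}{\bar\kappa}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Fractional and grey polymer measures:\\ Construction beyond the Flory exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct the Edwards measure of self-repelling fractional Brownian motion in dimensions $d=2,3$ for Hurst parameters $3/(d+2)\le H<2/d$ and every coupling constant. In the plane the values $H=5/6,9/10,13/14,\dots$ are excluded. In this range the self-intersection local time has divergences which are not constants. We cancel them by a local Wick polynomial in the velocity and prove that the regularized measures converge to a non-Gaussian limit. As an application we obtain a polymer measure for generalized grey Brownian motion.
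\end{abstract}

\section{Introduction}
\noindent One of the main uses of Donsker's delta is to count the self-intersections of a random path. Edwards \cite{Ed65} proposed to describe a polymer by weighting the paths $B$ with
\[
\exp\Bigl(-g\iint_{0<s<t<1}\delta(B_t-B_s)\,\rmd s\,\rmd t\Bigr),\qquad g>0.
\]
White noise analysis makes the exponent a Hida distribution, once finitely many chaos terms are removed \cite{FHSW97,DOS08}. It is much harder to make the exponential a probability measure. For Brownian motion this was done by Varadhan \cite{Va69} in the plane, and by Westwater \cite{We80} and Bolthausen \cite{Bo93} in three dimensions.

Grothaus, Jahnert, Riemann and da Silva \cite{GJRS15} carried Donsker's delta over to Mittag-Leffler measures, and thereby to generalized grey Brownian motion, see also \cite{GJ16}. This process is a fractional Brownian motion with a random variance \cite{MP08}. Its polymer measure therefore requires the fractional one for all coupling constants. In dimension $d$ and for Hurst parameter $H$ the interaction is subcritical when $Hd<2$. The closest earlier result known to us is the construction by Grothaus, Oliveira, da Silva and Streit \cite{GOSS11} for $Hd\le1$, with small $g$ if $Hd=1$. The centered self-intersection local time is known to exist in $L^2$ for $Hd<3/2$ \cite{HN05}.

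This work treats the range in which subtracting a constant is not enough even at first order in $g$. Shift the path by a smooth function $h$. Pairs of times at distance about $r$ then contribute $g\,r^{1-Hd}\exp(-|h'|^2r^{2-2H}/2)$ per unit length to the mean energy. The coefficient of $|h'|^2$ fails to be summable over dyadic $r\to0$ as soon as $H$ reaches Flory's exponent $3/(d+2)$. In the plane more and more powers of $|h'|^2$ diverge as $H\to1$.

We prove that a local polynomial in the velocity renormalizes the measure itself. For every $g>0$ the regularized measures converge to a non-Gaussian measure, see Theorem \ref{main}. For $d=3$ one quadratic counterterm suffices on the whole interval $3/5\le H<2/3$, up to the critical point. For $d=2$ we cover $3/4\le H<1$ with the exception of one sequence of values. The Mittag-Leffler case is Corollary \ref{grey}.

The proof is a renormalization group argument on a tree of time intervals. Several of its ideas are classical: finite range decompositions \cite{BGM04}, the tuning of relevant parameters \cite{BS73}, the separation of small and large fields \cite{GK85}, local nondeterminism \cite{Pi78}, and an inclusion-exclusion modeled on the lace expansion \cite{BS85}. Since intersection local times are not smooth functionals, we obtain the contraction from hypercontractivity and not from a Taylor expansion in the field. The Gaussian estimates are collected in the appendix.

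\section{The regularized polymer measures}
\noindent Let $B$ be a two-sided fractional Brownian motion in $\R^d$, $d\in\{2,3\}$, with $3/(d+2)\le H<2/d$. Put $\eta=1-H$ and $\kappa=2-Hd$. Let $M$ be the \emph{odd} integer with
\[
2M<1/\eta<2M+4 .
\]
It exists unless $d=2$ and $H\in\{5/6,9/10,13/14,\dots\}$, and these values are excluded throughout. For $d=3$ we have $M=1$. In all cases
\begin{equation}\label{exp}
\kappa\le1-2\eta,\qquad \bk:=\min(\kappa,1-2M\eta)>0,\qquad 1-(2M+2)\eta<\bk .
\end{equation}

Let $L$ be a large integer. The \emph{blocks} of level $j$ are the intervals $[iL^{-j},(i+1)L^{-j}]\subset[0,1]$. Each has $L$ \emph{children} of level $j+1$. We write $\xi_I$ for the increment of $B$ over $I$, divided by $|I|^H$. For intervals $A,A'\subset[0,1]$ with disjoint interiors let
\[
\alpha(A,A')=\int_A\int_{A'}\delta(B_t-B_s)\,\rmd s\,\rmd t\ \ge0 .
\]
This is the $L^2$-limit of the integrals in which $\delta$ is replaced by Gaussian kernels, see Lemma \ref{lnd}. Let $\alpha(I)$ be the sum of $\alpha(J,J')$ over the pairs $J<J'$ of children of $I$. Let $\cD_j$ be the set of pairs $s<t$ lying in different children of one block of level $j$, and put $\varrho(s,t)=(2\pi|t-s|^{2H})^{-d/2}$.

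The Wick powers $h_k(x)={:}|x|^{2k}{:}$ on $\R^d$ are given by
\[
\mathsf h_u(x):=(1-2u)^{-d/2}\exp\Bigl(-\frac{u|x|^2}{1-2u}\Bigr)=\sum_{k\ge0}\frac{(-u)^k}{k!}h_k(x).
\]
For $v\in\R^M$ we set $U_v=\sum_{k=1}^Mv_kh_k$.

\begin{definition}
Let $\cL_N$ be the sum of $\alpha(I)$ over all blocks of level less than $N$. For $g>0$ and $v_M>0$ the regularized polymer measure is the probability measure on $C(\R;\R^d)$ given by
\[
\rmd\nu_{g,N}=\mathrm{const}\cdot\exp\Bigl(-g\cL_N-\sum_{J\text{ of level }N}U_v(\xi_J)\Bigr)\rmd\PP .
\]
\end{definition}

Thus all intersections between different blocks of level $N$ are counted, as in \cite{We80}. We call these blocks \emph{leaves}.

\section{Backgrounds and weights}
\subsection{Backgrounds}
\noindent Let $\psi$ be the convolution of the indicator of $[-2/3,2/3]$ with two copies of the indicator of $[-1/6,1/6]$. It is supported in $[-1,1]$ and constant on $[-1/3,1/3]$. After multiplying $\psi$ by a constant we may realize $B$ as
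\[
B_t=\int_{\R\times(0,\infty)}a^{H-1}\Bigl[\psi\Bigl(\frac{t-y}a\Bigr)-\psi\Bigl(\frac{-y}a\Bigr)\Bigr]W(\rmd y,\rmd a),
\]
with an $\R^d$-valued white noise $W$. The \emph{tent} of a block $I$ is $\{(y,a):[y-a,y+a]\subset I\}$. Let $\cG_I$ be generated by the noise outside the tent. The \emph{background} $\phi_I$ is the restriction of $\E[B|\cG_I]$ to $I$, modulo constants. We always rescale it to $[0,1]$, so that its law does not depend on $I$. Note that $\xi_I$ is a function of $\phi_I$.

A function of $\phi_I$ and of the noise in the tent of $I$ is called \emph{local} at $I$. Its conditional expectation given $\cG_I$ is a function of $\phi_I$. Examples are $\alpha(I)$ and all variables local at a block $J\subset I$. Variables local at blocks with disjoint interiors are conditionally independent given the noise outside their tents.

For a signed measure $\mu$ of total mass zero let $Q(\mu)$ be the variance of one component of $\phi_I(\mu)$. By Lemma \ref{cov} we can fix a linear function $\ell(t)=c_0t$, $0<c_0\le1/2$, with $\mu(\ell)^2\le Q(\mu)/4$. Hence $\phi_I$ has the law of $\phi^-+X\ell$, where $X$ is standard normal in $\R^d$ and $\phi^-$ is an independent Gaussian field with covariance $Q^-\ge\frac34Q$.

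We write $\E_x$ for the expectation of variables local at $I$ given $X=x$. Only $d$ Gaussian coordinates are affected by this conditioning, and their variance decreases. So $\E_x$ has a bounded density with respect to $\E$, locally uniformly in $x$. If $J$ is a child of $I$, then under $\E_x$
\begin{equation}\label{mehler}
\phi_J\overset{\text{law}}=\phi^-+(L^{-\eta}x+X')\ell,\qquad X'\sim N\bigl(0,(1-L^{-2\eta})\mathrm{Id}\bigr).
\end{equation}

For an $O(d)$-invariant function $F$ of a background let $c_0^{2k}m_k(F)$ be the coefficient of $h_k(x)$ in the Hermite expansion of $\E_xF$. Put $m=(m_1,\dots,m_M)$. Then $m(U_v(\xi_I))=v$ and $|m(F)|\le C\|F\|_{4/3}$. Write $F_J=F(\phi_J)$. Summing over the children of $I$, we get from \eqref{mehler}
\begin{equation}\label{lin}
m\Bigl(\sum_J\E[F_J|\cG_I]\Bigr)=\Lambda m(F),\qquad\Lambda=\operatorname{diag}(\lambda_k),\quad\lambda_k=L^{1-2k\eta}.
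\end{equation}

For a child $J$ of $I$ put $n_J=\operatorname{dist}(J,\partial I)/|J|$. We call $J$ \emph{inner} if $n_J\ge n_0$ and \emph{outer} otherwise, where $n_0\ge3$ is the constant of Lemma \ref{contr}. There are at most $2n_0$ outer children. That lemma gives
\begin{equation}\label{hyp}
\|\E[F_J|\cG_I]\|_q\le\|F\|_{1+(q-1)/4}\qquad\text{for inner }J,
\end{equation}
and, for centered $O(d)$-invariant $F$,
\begin{equation}\label{con}
\sum_{J\text{ inner}}\|\E[F_J|\cG_I]\|_2\le(\Theta-4n_0)\|F\|_{4/3}+C|m(F)| .
\end{equation}
Here $\Theta\ge4n_0$ and $\Theta=O(L^{(1-(2M+2)\eta)_+}\log L)$. By \eqref{exp} we can choose $\theta\in[9/10,1)$ such that, for all large $L$,
\begin{equation}\label{L}
L^{\theta\bk}\ge160\,\Theta,\qquad L^{\theta\bk/3}\ge16n_0^2,\qquad L^{2\eta}\ge6 .
\end{equation}
We fix such an $L$. Constants $c,C$ may depend on $d,H,L$.

\subsection{Weights}
\noindent A \emph{system of depth $N$} assigns to each block $I$ of level at most $N$ a bounded function $\chi_I\ge0$ of $\phi_I$. Its weights are $w_I=\chi_I$ for leaves, and otherwise
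\[
w_I=\chi_Ie^{-g\alpha(I)}w_I^\circ,\qquad w^\circ_I=\prod_{J\text{ child of }I}w_J,\qquad Z_I^0=\E[e^{-g\alpha(I)}w_I^\circ|\cG_I].
\]
We put $Z_I=\E[w_I|\cG_I]$. In all our systems $\chi_I$ is an $O(d)$-invariant function depending only on the level $j$ of $I$. We then also write $\chi_j,Z_j$ and so on.

Fix $I$ of level $j$. \emph{Mark} $r\ge1$ blocks strictly inside $I$, together with their ancestors strictly inside $I$. The \emph{side blocks} are the unmarked children of $I$ or of marked blocks. With $\alpha(J):=0$ for leaves we have
\begin{equation}\label{split}
w_I^\circ=\prod_{\text{marked}}\chi_Je^{-g\alpha(J)}\prod_{\text{side}}w_J .
\end{equation}

\begin{lemma}\label{dom}
Assume $\chi_k,Z_k\le b_k$ with $b_k\ge1$, and put $b=\prod_{k>j}b_k^L$. If $\Psi\ge0$ does not depend on the noise in the tents of the side blocks, then
\[
\E[\Psi w_I^\circ|\cG_I]\le b^r\,\E[\Psi|\cG_I].
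\]
This remains true if factors in \eqref{split} are omitted, or are taken from a second system with the same bounds.
\end{lemma}
\begin{proof}
Bound each $e^{-g\alpha(J)}$ in the first product by $1$. Integrating the noise in the side tents then replaces each side weight by $Z_J$. There are at most $rL$ marked or side blocks on each level.
\end{proof}

When $\Psi$ contains factors $\alpha$, we first split each of them into terms $\alpha(A,A')$ with $A,A'$ inside leaves, and mark these leaves.

\section{The truncated flow}
\noindent In this section we choose the counterterm. We do so for weights which are cut off from above, and remove this truncation in the next section.

The coupling constant on level $j$ is $\eps_j=gL^{-j\kappa}$. Let $\eps_*$ be a small constant and let $j_0\ge0$ be the first level with $\eps_{j_0}\le\eps_*$. By $o(1)$ we denote quantities which tend to zero with $\eps_{j_0}$, uniformly in $g$, $N$ and the level. For $j\ge j_0$ put
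\[
\be_j=\eps_{j_0}L^{-\bk(j-j_0)},\quad\delta_j=\be_j^{\,\theta},\quad b_j=1+\delta_j^{1/4},\quad e_j=\sum_{i=j_0}^{j-1}\lambda_M^{i-j}\eps_i .
\]
For $j>j_0$ each term of $e_j$ is at most $\be_j$, and the first or the last is at least $\be_j/L$. Hence
\[
\eps_j\le\be_j\le Le_j,\qquad e_j\le(j-j_0)\be_j=o(\delta_j).
\]

Let $N>j_0$ and $v\in\R^M$. The \emph{truncated system} is defined for $j=N,\dots,j_0$ as follows. On leaves put $Z_I^0=\exp(-U_v(\xi_I))$. On each level let $a_j$ be the unique number for which
\[
Z_I=\min(a_jZ_I^0,b_j)
\]
has mean $1$. Thus $\chi_I=Z_I$ on leaves, and $\chi_I=\min(a_j,b_j/Z^0_I)$ otherwise. Put $K_I=Z_I-1$. Define the centered remainders $R_I$ by $K_I=-U_v(\xi_I)+R_I$ on leaves, and otherwise by
\begin{equation}\label{flow}
K_I=\sum_J\E[K_J|\cG_I]-g\bigl(\E[\alpha(I)|\cG_I]-\E\alpha(I)\bigr)+R_I .
\end{equation}
All these objects depend continuously on $v$.

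\subsection{One step}
\begin{lemma}\label{step}
There is $\omega=o(1)$ with the following property, where $\tau_j=\omega\eps_j+\be_j^{\,9/8}$. The bounds
\begin{equation}\label{bounds}
\|K_j\|_2\le\delta_j,\quad\|\chi_j-1\|_2\le2\delta_j,\quad|a_j-1|\le C\be_j,\quad\|R_j\|_{4/3}\le\tau_j
\end{equation}
hold for $j=N$ if $v=O(e_N)$. They hold for $j<N$ if they hold on all levels $i>j$ and $m(K_{j+1})=O(e_{j+1})$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_j$. For $j=N$ and $|a-1|\le\delta^{1/4}/4$ we have
\[
|\min(ae^{-U_v},b_N)-a(1-U_v)|\le C\delta^{-1/4}U_v^2 .
\]
So $a_N-1$ and $\|R_N\|_2$ are $O(\delta^{7/4})$, and \eqref{bounds} follows.

Let $j<N$. Lemma \ref{dom} applies with $b=1+o(1)$. Put $Y=\E[\prod_JZ_J|\cG_I]$ and
\[
u=Y-Z^0_I=\E[(1-e^{-g\alpha(I)})w_I^\circ|\cG_I].
\]

\emph{The new interaction.} By Lemmas \ref{dom} and \ref{lnd},
\begin{equation}\label{u}
0\le u\le g\E[\alpha(I)w_I^\circ|\cG_I]\le(1+o(1))g\E[\alpha(I)|\cG_I]\le C\eps_j ,
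\end{equation}
and $g^2\E[\alpha(I)^2w^\circ_I]\le C\eps_j^2$.

For a lower bound fix $\tau>0$. Let $A,A'$ be subintervals of leaves which lie in different children $J_1,J_2$, at distance at least $\tau|I|$ from $\partial J_1\cup\partial J_2$. Mark the two leaves. The first product in \eqref{split} is at least $1-\sum_{\text{marked}}(|\chi_J-1|+g\alpha(J))$. Also $\prod_{\text{side}}Z_J\ge1-\sum_{\text{side}}|K_J|$. With Lemma \ref{dom} we get
\[
\E[\alpha(A,A')w_I^\circ]\ge\E\alpha(A,A')-2\sum_\Psi\E[\alpha(A,A')\Psi],
\]
where $\Psi$ runs through the variables $|\chi_J-1|$, $g\alpha(J)$, $|K_J|$ in these sums. Their means add up to at most $C\delta$. Each $\Psi$ is independent of the noise in the tent of $J_1$ or in that of $J_2$. Integrating this noise bounds $\alpha(A,A')$ by $C_\tau|A||A'||I|^{-Hd}$.

We sum over $A,A'$ and let $\tau\to0$ slowly. Since $1-e^{-y}\ge y-y^2$, this gives $\E u\ge(1-o(1))g\E\alpha(I)$. Together with \eqref{u} it shows that
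\begin{equation}\label{u2}
u-g\E[\alpha(I)|\cG_I]=o(\eps_j)
\end{equation}
in $L^1$, and then in $L^2$ by the uniform bound.

\emph{The product.} Since $|K_J|\le1$, we have $\|K_J^2\|_{4/3}\le\delta^{3/2}$. Moreover
\begin{align}
\Bigl|\prod Z_J-1-\sum K_J\Bigr|&\le C\sum K_J^2,\label{prod}\\
\Bigl|\prod Z_J-1-\sum_{\text{inner}}K_J\Bigr|&\le2\sum_{\text{outer}}|K_J|+C\sum_{\text{inner}}K_J^2 .\nonumber
\end{align}
The first line and \eqref{u} give $|\E Z_I^0-1|\le C\be_j$. The second line, \eqref{hyp} and \eqref{con} give
\[
\|Z_I^0-1\|_2\le\Theta\delta_{j+1}+C(e_{j+1}+\delta^{3/2}+\eps_j)\le\delta/2 .
\]

\emph{The truncation.} For $|a-1|\le\delta^{1/4}/4$ we have $(aZ_I^0-b_j)_+\le C\delta^{-1/4}(Z^0_I-1)^2$. This variable is bounded and has mean $O(\delta^{7/4})$, so its $L^{4/3}$-norm is $O(\delta^{21/16})$. It follows that $a_j\E Z_I^0=1+O(\delta^{7/4})$. The first three bounds now follow from
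\[
|K_I|\le|a_jZ_I^0-1|,\qquad|\chi_I-a_j|\le|a_jZ^0_I-1|.
\]
Up to a constant, $K_I$ equals $Y-u+(a_j-1)(Z_I^0-1)-(a_jZ_I^0-b_j)_+$. So the last bound follows from \eqref{u2}, \eqref{prod} and $21\theta/16>9/8$.
\end{proof}

\subsection{The counterterm}
\noindent A Gaussian integration gives, for $I$ of level $j$,
\begin{equation}\label{first}
g\E_x\alpha(I)=\eps_j\int_{\cD_0}\varrho(s,t)\,\mathsf h_{u}(x)\,\rmd s\,\rmd t,\qquad u=\tfrac12c_0^2|t-s|^{2\eta}\le\tfrac18 .
\end{equation}
Hence $m(g\E[\alpha(I)|\cG_I])=\eps_jf$, where
\[
f_k=\frac1{k!}\int_{\cD_0}\varrho(s,t)\bigl(-\tfrac12|t-s|^{2\eta}\bigr)^k\,\rmd s\,\rmd t .
\]
Put $\bar v_j=-\sum_{i=j_0}^{j-1}\eps_i\Lambda^{i-j}f$. Then $|\bar v_j|\le Ce_j$. Because $M$ is odd, the last entry of $\bar v_j$ is $|f_M|e_j$.

The \emph{first order potential} is $V_I=U_{\bar v_N}(\xi_I)$ on leaves, and otherwise
\[
V_I=\sum_J\E[V_J|\cG_I]+g\bigl(\E[\alpha(I)|\cG_I]-\E\alpha(I)\bigr).
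\]
By \eqref{lin} we have $m(V_j)=\bar v_j$.

\begin{lemma}\label{coercive}
For $j_0<j\le N$ and all $x$ we have $\E_xV_j\ge e_j(c|x|^{2M}-C)$.
\end{lemma}
\begin{proof}
By \eqref{mehler}, a block of level $i$, $j\le i<N$, contributes \eqref{first} with $\eps_i$ in place of $\eps_j$ and $uL^{-2\eta(i-j)}$ in place of $u$, minus its mean. Expand to order $M$ in $u$. Together with the leaves, the Taylor polynomials add up to $\sum_kc_0^{2k}m_k(V_j)h_k(x)$, which satisfies the claimed bound.

The derivative $\partial_u^{M+1}\mathsf h_u$ is $\mathsf h_u$ times a polynomial in $|x|^2$ with leading coefficient $(1-2u)^{-2M-2}$. It is therefore bounded below, uniformly in $x$ and $0\le u\le1/8$. By \eqref{exp} the remainders add up to at least
\[
-C\sum_{i\ge j}\eps_iL^{(i-j)(1-(2M+2)\eta)}\ge-C\eps_j .\qedhere
\]
\end{proof}

\begin{proposition}\label{tune}
For each $N>j_0$ there is $v=\bar v_N+o(e_N)$ such that $m(K_{j_0})=0$ and, for $j_0\le j\le N$, the bounds \eqref{bounds} hold and
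\[
\|K_j+V_j\|_{4/3}=o(e_j+\eps_j).
\]
\end{proposition}
\begin{proof}
Let $r_i(v)$ be the projection of $m(R_i)$ onto the ball of radius $C\tau_i$, with $C$ so large that \eqref{bounds} implies $r_i=m(R_i)$. The definition of $\tau_i$ gives $\sum_{i=j_0}^{j-1}\lambda_M^{i-j}\tau_i=o(e_j)$. By Brouwer's theorem there is a solution of
\[
v=\bar v_N+r_N(v)+\sum_{i=j_0}^{N-1}\Lambda^{i-N}r_i(v).
\]
From \eqref{flow} we have $m(K_j)=\Lambda m(K_{j+1})-\eps_jf+m(R_j)$. Downward induction with Lemma \ref{step} therefore proves \eqref{bounds} and
\[
-m(K_j)=\bar v_j+\sum_{i=j_0}^{j-1}\Lambda^{i-j}r_i(v)
\]
on all levels. In particular $m(K_{j_0})=0$ and $m(K_j+V_j)=o(e_j)$.

The last claim is clear for $j=N$. For $j<N$, \eqref{flow} and \eqref{con} yield
\[
\|K_j+V_j\|_{4/3}\le\Theta\|K_{j+1}+V_{j+1}\|_{4/3}+o(e_{j+1}).
\]
Now iterate, using \eqref{L} and $e_k\le L^{-\bk(k-j)}(e_j+(k-j)\eps_j)$.
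\end{proof}

From now on $v=v(g,N)$ is the lexicographically smallest solution of the fixed point equation. It is a Borel function of $g$, and $v_M>0$.

\section{Stability}
\noindent The quadratic terms in the background grow by the factor $\lambda_1\ge L^\kappa$ on each level. Smallness of the coupling alone therefore does not control large backgrounds. Here we use the sign in Lemma \ref{coercive}.

Put $a_j=1$ for $j<j_0$. The \emph{untruncated system} $\hat w,\hat Z$ has $\chi_I=a_Ne^{-U_v(\xi_I)}$ on leaves and $\chi_I=a_j$ otherwise. Thus $\hat w_{[0,1]}$ is a multiple of the density of $\nu_{g,N}$. For $j_0\le k\le N$ the system $w^{(k)},Z^{(k)}$ has the truncated factors on the levels $j\ge k$, and $\chi_j=a_j$ for $j<k$. Clearly $w^{(k)}\le\hat w$.

Fix $\sigma\ge0$ and put
\[
\sigma_j=\sigma\lambda_1^{-j},\qquad F_I=\hat Z_I\exp(\sigma_j|\xi_I|^2),\qquad n_j^q(x)=(\E_xF_I^q)^{1/q}.
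\]
By the Cauchy-Schwarz inequality $\sigma_j|\xi_I|^2\le\sum_J\sigma_{j+1}|\xi_J|^2$. Hence $F_I\le a_j\E[\prod_JF_J|\cG_I]$.

\begin{lemma}\label{prop}
For $j<N$ and $q\ge L$, with $X'$ as in \eqref{mehler},
\[
n_j^q(x)\le a_j\bigl\|n_{j+1}^{4n_0^2q}(L^{-\eta}x+X')\bigr\|_{4L^2q}^L .
\]
\end{lemma}
\begin{proof}
We work under $\E_x$. Put $q_J=4(n_J+1)^2q\le4L^2q$, so that $\sum_J1/q_J\le1/q$. Two applications of H\"older's inequality give
\[
n_j^q(x)\le a_j\prod_J\bigl\|\E[F_J^L|\cG_I]^{1/L}\bigr\|_{q_J}.
\]
For outer $J$ we have $q_J\le4n_0^2q$, and we use Jensen's inequality and \eqref{mehler}.

Let $J$ be inner and $n=n_J$. By \eqref{inner} the covariance of the $\cG_I$-measurable part of $\phi_J$ is at most that of $X'\ell+n^{-1}\phi^-$. With independent copies $\phi^-_1,\phi^-_2$ of $\phi^-$ write
\[
\phi_J=(L^{-\eta}x+X')\ell+n^{-1}\phi_1^-+\sqrt{1-n^{-2}}\,\phi_2^-
\]
in law. By Jensen's inequality the norm can only increase if we average over $\phi_2^-$ alone. For fixed $X'$ we now apply \eqref{nelson} to $F_J^L$. The resulting exponent of $F_J$ is at most $L+q_J/n^2\le17q\le4n_0^2q$.
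\end{proof}

\begin{proposition}\label{stab}
Put $p_j=\delta_j^{-1/3}$.
\begin{enumerate}
\item[(a)] For $j_0<j\le N$ we have $\|\hat Z_j\|_{p_j}\le1+\delta_j$. For all $j\ge0$, $\sigma\ge0$ and $q<\infty$ we have $\limsup_N\|F_j\|_q<\infty$.
\item[(b)] We have $\|\hat Z_{j_0}-Z_{j_0}\|_2=o(\eps_{j_0})$ and $\lim_k\limsup_N\|\hat Z_0-Z_0^{(k)}\|_1=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\lambda_1^je_j\to\infty$. For $M=1$ this follows from $\lambda_1\ge L^\kappa$, and for $M>1$ from $\lambda_1>\lambda_M$. Let $j_1>j_0$ be minimal with $\sigma_j\le\eps_{j_0}e_j$ for all $j\ge j_1$. We prove for $j=N,\dots,j_1$ that
\begin{equation}\label{ind}
n_j^{p_j}(x)\le1+A_2e_j\ \text{ for all }x,\qquad n_j^{p_j}(x)\le1-A_1e_j\ \text{ for }|x|\ge r_0 .
\end{equation}
The constant $A_1\ge1$ is chosen so that $a_j\le1+A_1e_j$ for $j>j_0$. Then $A_2$ and $r_0$ are chosen large, then $r_1$ below, and finally $\eps_*$ small. We use that $\|1+eG\|_p=1+e\E G+o(e)$ for bounded $G$ and $pe=o(1)$.

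On leaves $F_N\le\exp(e_N(C-c|\xi|^{2M}))$. Under $\E_x$ the variable $\xi$ is normal with mean $c_0x$ and variance at most $1$. This gives \eqref{ind} for $j=N$. Now assume it on all levels greater than $j$.

\emph{Large slopes.} By \eqref{L} we can apply Lemma \ref{prop} with $q=4p_j$ and insert \eqref{ind}. First this gives
\begin{equation}\label{crude}
\sup_xn_j^{4p_j}(x)\le a_j(1+A_2e_{j+1})^L\le1+\delta_j .
\end{equation}
The bound $1+\delta_j$ holds on leaves as well. If $|x|\ge r_1$ with a large constant $r_1$, the event $|L^{-\eta}x+X'|<r_0$ has small probability. Therefore
\[
n_j^{4p_j}(x)\le(1+A_1e_j)\bigl(1-\tfrac12A_1e_{j+1}\bigr)^L\le1-A_1e_j ,
\]
where we used $Le_{j+1}\ge L^{2M\eta}e_j\ge6e_j$.

\emph{The truncation error.} For $i\ge j$ put $d_i=\E(\hat Z_i-Z_i)$ and $t_i=\E(a_iZ_i^0-b_i)_+$. As $a_iZ^0_i\le F_i$, \eqref{crude} yields
\[
t_i\le b_i^{1-p_i}\E F_i^{p_i}\le C\exp(-\tfrac12\delta_i^{-1/12}).
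\]
We have $d_N=t_N$. For $i<N$, replacing the weights of the children one at a time gives
\begin{equation}\label{d}
d_i\le t_i+a_i\sum_J\E\Bigl[(\hat Z_J-Z_J)\prod_{J'\ne J}\hat Z_{J'}\Bigr]\le t_i+4L\,d_{i+1}^{\,1-L/p_{i+1}} .
\end{equation}
The second step uses H\"older's inequality with exponent $p_{i+1}/L$ for the measure $(\hat Z_J-Z_J)\rmd\PP\le\hat Z_J\rmd\PP$, and then \eqref{crude}. Since $\prod_i(1-L/p_i)\ge1/2$, we obtain
\begin{equation}\label{d2}
d_j\le\sum_{i\ge j}(4L)^{i-j}t_i^{1/2}=O(\delta_j^{10}).
\end{equation}
Interpolation with $L^4$ shows $\|\hat Z_j-Z_j\|_2=o(\be_j)$. Moreover $0\le F_j-\hat Z_j\le\sigma_j|\xi|^2F_j$. Hence $\|F_j-1-K_j\|_2=o(e_j)$.

\emph{Bounded slopes.} Let $|x|\le r_1$ and write $p=p_j$, $F=F_j$. Taylor's formula gives
\[
F^p\le1+p(F-1)+2p^2(F-1)^2+F^p\mathbf 1_{\{F>1+1/p\}} .
\]
Recall that $\E_x$ has a bounded density. The third term thus has expectation $O(\delta_j^{4/3})$. By \eqref{crude} and the inequalities of H\"older and Chebyshev, the fourth has expectation $O((p^2\delta_j^2)^{3/4})=O(\delta_j)$. As $\delta_j/p=o(e_j)$, Proposition \ref{tune} and Lemma \ref{coercive} imply
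\[
n_j^p(x)\le1-\E_xV_j+o(e_j)\le1+e_j(C+1-c|x|^{2M}).
\]
Here $c,C$ are the constants of Lemma \ref{coercive}. This completes the induction.

For $\sigma=0$ we have $j_1=j_0+1$, and \eqref{crude} gives the first claim in (a). For the second, iterate Lemma \ref{prop} from level $j$ to a level $k\ge j_1$ with $(4n_0^2)^{k-j}\max(q,L)\le p_k$. Such a level exists by \eqref{L}.

For (b) take $\sigma=0$. The proofs of \eqref{crude} and \eqref{d2} also apply to $j=j_0$, which gives the first claim. For $Z^{(k)}$ in place of $Z$, \eqref{d} and \eqref{d2} hold with $t_i$ replaced by $0$ for $i<k$. On the finitely many levels $i<j_0$, part (a) gives $d_i\le C_g\,d_{i+1}^{1/2}$ for large $N$. This proves the second claim.
\end{proof}

\section{Removal of the cutoff}
\noindent We now compare the depths $N$ and $N+1$. The recursion \eqref{flow} is not closed, because $\alpha(I)$ depends on the fine structure of the path. We show that a small block affects it only through a chain of intersections.

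Fix $I$ of level $j$. For $J\subset I$ of level $k>j$ let $I=J_j\supset\dots\supset J_k=J$ be its ancestors. For $j\le i<i'\le k$ put $\beta_J(i,i')=g\sum_{J'}\alpha(J_{i'},J')$, where $J'$ runs through the children of $J_i$ other than $J_{i+1}$. For $\rho\ge1$ put
\[
\Gamma_J^\rho=\sum_{r\ge1}\rho^r\sum_{j=i_0<\dots<i_r=k}\ \prod_{l=1}^r\beta_J(i_{l-1},i_l).
\]

\begin{lemma}\label{chain}
There are numbers $\pi_J$ such that $\E[\Gamma^\rho_J|\cG_I,\phi_{J'}]\le\pi_J$ for all blocks $J'\subset I$ of level $k$ or $k+1$, and
\[
\sum_J\pi_J\le C\eps_j,\qquad\sum_J\E[\Gamma_J^\rho\,g\alpha(J)|\cG_I]\le C\eps_j\eps_k .
\]
The sums are over the blocks $J\subset I$ of level $k$. The constant depends on upper bounds for $\rho$ and $\eps_j$.
\end{lemma}
\begin{proof}
Fix $i_0,\dots,i_r$ and apply Lemma \ref{lnd}, with endpoints of children as separating points. The integrand does not depend on $J$, and it depends on $J'$ only through its level. The domains for different $J$ are disjoint, since $t_r\in J$. In their union, $s_l$ and $t_l$ lie in different children of the block of level $i_{l-1}$ containing $t_{l-1}$, or of $I$ if $l=1$.

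Integrate in the order $l=r,\dots,1$ and use \eqref{int}. The sum over $J$ is at most $\prod_lCl^2\eps_{i_{l-1}}$. Summing over the levels gives
\[
\sum_r(C\rho\eps_j)^r\,r!^2L^{-\kappa r(r-1)/2}\le C\eps_j .
\]
The factor $g\alpha(J)$ adds one integration, which contributes $C(r+1)^2\eps_k$.
\end{proof}

Let $w$ be the truncated system or one of the systems $w^{(k_0)}$, of depth $N$. Let $w'$ be its counterpart of depth $N+1$. Put $\Delta_N=2\delta_N$. For $i<N$ let $\Delta_i$ be any upper bound for $\|Z_i-Z_i'\|_2+\|\chi_i-\chi_i'\|_2$.

\begin{lemma}\label{diff}
For $j<N$ and a child $J$ of $I$ put $\Pi_J=\prod_{J'<J}Z'_{J'}\prod_{J'>J}Z_{J'}$. Then
\[
\Bigl\|Z_I^0-Z_I^{0\prime}-\sum_J\E[(Z_J-Z'_J)\Pi_J|\cG_I]\Bigr\|_2\le C\eps_j\sum_{k=j+1}^N2^{k-j}\Delta_k .
\]
The constant depends on upper bounds for $\eps_j$ and for $b$ in Lemma \ref{dom}.
\end{lemma}

\begin{proof}
Let $J\subset I$ have level $k\in(j,N]$. Taking products over its siblings, put
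\[
O_J=\prod_{J'<J}w'_{J'}\prod_{J'>J}w_{J'},\qquad\Omega_J=\prod_{j<i\le k}O_{J_i}\prod_{j<i<k}\chi'_{J_i}.
\]
Write $g\sum_{i=j}^{k-1}\alpha(J_i)$ as a sum of terms $g\alpha(A,A')$ over pairs of blocks of level $N$, called \emph{bonds}. A bond \emph{crosses} $i$ if exactly one of its two blocks lies in $J_i$. Let $G_J^S$ be the sum over the bonds which cross no $i\in S$. Define
\[
\Phi_J=\sum_{S\subset\{j+1,\dots,k\}}(-1)^{|S|}e^{-G_J^S},\qquad
\Psi_J=\sum_{S\subset\{j+1,\dots,k-1\}}(-1)^{|S|}e^{-G_J^{S\cup\{k\}}},
\]
and $\Phi_I=1$. Then $\Phi_{J_{k-1}}e^{-g\alpha(J_{k-1})}=\Phi_J+\Psi_J$. Moreover $\Omega_J\Psi_J$ does not depend on the noise in the tent of $J$.

We telescope $w_I^\circ-w_I^{\circ\prime}$ over the children and split $e^{-g\alpha(I)}=\Phi_J+\Psi_J$. In the term with $\Psi_J$ we integrate the tent of $J$. In the term with $\Phi_J$ we telescope $w_J-w_J'$ and repeat. The result is that $Z_I^0-Z_I^{0\prime}$ is the conditional expectation of
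\begin{equation}\label{lace}
\sum_{J\subsetneq I}\Omega_J\Psi_J(Z_J-Z_J')+\sum_{\text{level}<N}\Omega_J\Phi_J(\chi_J-\chi_J')e^{-g\alpha(J)}w^\circ_J+\sum_{\text{level }N}\Omega_J\Phi_J(w_J-w_J').
\end{equation}

Given $B$, declare the bonds open independently, with probabilities $1-e^{-g\alpha(A,A')}$. Then $e^{-G_J^S}$ is the probability that every open bond crosses some $i\in S$. If one of $j+1,\dots,k$ is crossed by no open bond, the alternating sum of the indicators of these events vanishes.

Otherwise choose an open bond crossing $k$. It belongs to some $\alpha(J_i)$, $i<k$. If $i>j$, choose an open bond crossing $i$, and continue. This produces distinct open bonds, one from each factor of a term of $\Gamma_J^1$. Hence
\[
|\Phi_J|\le2^{k-j}\Gamma^1_J,\qquad|\Psi_J|\le2^{k-j}\Gamma^1_{J_{k-1}}\quad(k\ge j+2).
\]
For $k=j+1$ we have $|\Psi_J-1|\le g\alpha(I)\le\sum_{J'}\Gamma^1_{J'}$, with $J'$ running through the children of $I$. Replacing these $\Psi_J$ by $1$ gives the main term. On level $N$ we use
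\[
|w_J-w_J'|\le C\Bigl(|K_J|+|\chi_J'-1|+g\alpha(J)+\sum_{J'\text{ child of }J}|K'_{J'}|\Bigr).
\]

Lemma \ref{dom} removes the weights from the error terms of \eqref{lace}, at the cost of replacing $\Gamma^1$ by $b^4\Gamma^{b^2}$. In each term $\Gamma^{b^2}$ is then multiplied either by $g\alpha(J)$, or by a function of a single background with $L^2$-norm at most $C\Delta_k$. Lemma \ref{chain} finishes the proof.
\end{proof}

\begin{proposition}\label{conv}
As $N\to\infty$, the variable $\hat Z_0$ converges in $L^2$ to a limit with positive mean.
\end{proposition}

\begin{proof}
\emph{The truncated system.} For $j_0\le j<N$ put $\Delta_j=20\|Z_j^0-Z_j^{0\prime}\|_2$. Between $a_j$ and $a_j'$ the function $a\mapsto\E\min(aZ_j^0,b_j)$ has slope at least $1/2$. So $|a_j-a_j'|\le\Delta_j/5$, and $\Delta_j$ is admissible in Lemma \ref{diff}. The truncation is active with probability $o(1)$. Therefore $Z_j-Z_j'$ and $Z_j^0-Z_j^{0\prime}$ differ by a constant and a term which is $o(\Delta_j)$ in $L^{4/3}$.

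Put $D_J=Z_J-Z_J'$. We have $\Pi_J\le2$ and $\|\Pi_J-1\|_4=o(1)$. Hence $\|D_J(\Pi_J-1)\|_{4/3}=o(\Delta_{j+1})$. For inner $J$, H\"older's inequality and \eqref{hyp} also give
\[
\|\E[D_J(\Pi_J-1)|\cG_I]\|_2\le\bigl\|\E[|D_J|^{4/3}|\cG_I]\bigr\|_3^{3/4}\,\|\Pi_J-1\|_4=o(\Delta_{j+1}).
\]
With $z_j=m(K_j-K_j')$, Lemma \ref{diff}, \eqref{lin} and \eqref{con} now yield
\begin{align*}
\Delta_j&\le20\,\Theta\Delta_{j+1}+C|z_{j+1}|+o(1)\sum_{k>j}2^{k-j}\Delta_k,\\
|z_j-\Lambda z_{j+1}|&\le o(1)\sum_{k\ge j}2^{k-j}\Delta_k .
\end{align*}
Let $\gamma=L^{\theta\bk}/2\ge80\,\Theta$ and $y=\max_{j_0\le j\le N}\gamma^{j-N}\Delta_j$. Since $z_{j_0}=0$ and $\lambda_M\ge2\gamma$, the second line gives $|z_j|\le o(1)\gamma^{N-j}y$. The first line then gives $\gamma^{j-N}\Delta_j\le y/2$ for $j<N$. Thus $y=\Delta_N$, that is,
\[
\Delta_j\le2^{1+j-N}\delta_j .
\]
In particular $Z_j$ converges in $L^2$ for each $j\ge j_0$. Call the limit $Z_j^\infty$.

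\emph{The untruncated system.} Fix $k\ge j_0$. The system $w^{(k)}$ satisfies the assumption of Lemma \ref{dom} with $b$ bounded in $N$. Also $\sum_{i\ge k}2^i\Delta_i=O(2^{-N})$. Applying Lemma \ref{diff} on the levels $k-1,\dots,0$ shows that $Z_0^{(k)}$ changes by $O(2^{-N})$ in $L^2$ from depth $N$ to depth $N+1$. By Proposition \ref{stab}(b), $\hat Z_0$ converges in $L^1$. By part (a) it converges in $L^2$.

\emph{Positivity.} Jensen's inequality and \eqref{u} give $Z_I^0\ge Y\exp(-C\eps_j/Y)$, where $Y=\E[\prod Z_J|\cG_I]$. In the limit, $Z_I^\infty=0$ therefore implies $\sum_J\PP(Z_J^\infty=0|\cG_I)\ge1$. Put $q_j=\PP(Z_j^\infty=0)\le\delta_j^2$. We use Markov's inequality for the outer children, and Chebyshev's inequality with \eqref{hyp} for the inner ones:
\[
q_j\le4n_0q_{j+1}+Cq_{j+1}^{3/2}\le5n_0q_{j+1}.
\]
Hence $q_{j_0}\le(5n_0)^{k-j_0}\delta_k^2\to0$ by \eqref{L}. So $y_N=\E\prod Z_J$, with the product over the blocks of level $j_0$, has a positive limit. Finally $\hat w_{[0,1]}\ge e^{-g\cL_{j_0}}\prod w_J$. Jensen's inequality and Lemma \ref{dom} give $\E\hat Z_0\ge y_N\exp(-C_g/y_N)$.
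\end{proof}

\section{The polymer measure}
\noindent For $\vartheta\in C_c^\infty(\R;\R^d)$ put $\langle\dot B,\vartheta\rangle=-\int\vartheta'(t)\cdot B_t\,\rmd t$. The function $h_\vartheta(t)=\E[B_t\langle\dot B,\vartheta\rangle]$ is smooth. The $S$-transform of a measure $\nu$ is
\[
S\nu(\vartheta)=\exp\bigl(-\tfrac12\E\langle\dot B,\vartheta\rangle^2\bigr)\int e^{\langle\dot B,\vartheta\rangle}\,\rmd\nu .
\]
For smooth $h$ we define the renormalized mean self-intersection local time of $B+h$ by
\[
\mathcal I(h)=\sum_{j\ge0}\int_{\cD_j}\varrho(s,t)\Bigl[e^{-\frac{|h(t)-h(s)|^2}{2|t-s|^{2H}}}-\sum_{k=0}^M\frac{(-|t-s|^{2\eta})^k}{2^kk!}\int_0^1|h'|^{2k}\Bigr]\rmd s\,\rmd t .
\]
The convergence of this series is part of the next proof.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $3/(d+2)\le H<2/d$, with $H\notin\{5/6,9/10,13/14,\dots\}$. Let $L$ be sufficiently large, depending on $d$ and $H$. For every $g>0$ there are coefficients $v(g,N)$ such that $\nu_{g,N}$ converges weakly on $C(\R;\R^d)$, as $N\to\infty$, to a probability measure $\nu_g$. It has the following properties.
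\begin{enumerate}
\item[(i)] Its finite dimensional distributions have densities with respect to those of $B$, and these belong to $L^q$ for all $q<\infty$. Its paths are locally H\"older continuous of every order less than $H$.
\item[(ii)] $\int e^{\sigma|B_1|^2}\rmd\nu_g<\infty$ for all $\sigma$. In particular $\nu_g$ is not Gaussian.
\item[(iii)] $S\nu_g(\vartheta)=1-g\,\mathcal I(h_\vartheta)+o(g)$ as $g\to0$, for every $\vartheta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Psi\ge0$ be a function of $B_{t_1},\dots,B_{t_n}$, and mark leaves containing those $t_i$ which lie in $[0,1]$. The product of the factors of $\hat w_{[0,1]}$ belonging to marked blocks is bounded. Hence $\E[\Psi\hat w_{[0,1]}]\le C\E[\Psi\prod_{\text{side}}\hat Z_J]$.

There are at most $nL$ side blocks per level, and $\sum_j(p_j^{-1}+\delta_j)<\infty$. By H\"older's inequality and Proposition \ref{stab}(a), the product is bounded in every $L^q$ for large $N$. With Proposition \ref{conv} we get, for each $q>1$ and large $N$,
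\[
\int\Psi\,\rmd\nu_{g,N}\le C_{g,n,q}\|\Psi\|_q ,
\]
uniformly in the times. Kolmogorov's criterion gives tightness, and (i) holds for every limit point.

By Lemma \ref{cov}, $h=h_\vartheta$ is a Cameron-Martin shift of $\phi_{[0,1]}$. Let $\mathcal E_h$ be the corresponding density, which lies in all $L^q$, $q<\infty$. Applying the Cameron-Martin formula to $B$ and to $\phi_{[0,1]}$ gives
\begin{equation}\label{S}
S\nu_{g,N}(\vartheta)=\frac{\E\,\hat w_{[0,1]}(B+h)}{\E\hat Z_0}=\frac{\E[\hat Z_0\mathcal E_h]}{\E\hat Z_0}.
\end{equation}
This converges for every $\vartheta$ by Proposition \ref{conv}. So the Laplace transforms of all $\langle\dot B,\vartheta\rangle$ converge, and the limit point is unique.

Next, $\int e^{\sigma|B_1|^2}\rmd\nu_{g,N}=\E F_0/\E\hat Z_0$ is bounded for large $N$ by Proposition \ref{stab}(a). By (i) the law of $B_1$ under $\nu_g$ has a Lebesgue density, so it cannot be Gaussian. This proves (ii).

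For (iii) let $g\le\eps_*$, so that $j_0=0$. Propositions \ref{tune} and \ref{stab}(b) give $\|\hat Z_0-1+V_0\|_{4/3}=o(g)$. Hence \eqref{S} equals $1-\E[V_0\mathcal E_h]+o(g)$, uniformly in $N$.

We compute this expectation. The blocks of level $j<N$ contribute $g$ times the $j$-th term of $\mathcal I(h)$ without the summands $k\ge1$. Since $\E h_k(\xi+x)=|x|^{2k}$, the leaves contribute
\[
-\sum_{k=1}^M\sum_{j<N}\eps_j\lambda_k^jf_k\Bigl(\int_0^1|h'|^{2k}+O(L^{-N})\Bigr).
\]
By scaling these are the missing summands, up to an error which vanishes as $N\to\infty$.

Finally expand the exponential in the $j$-th term of $\mathcal I(h)$ to order $M$. The remainder contributes $O(L^{j(1-\kappa-(2M+2)\eta)})$. For each order $k\le M$ the sum over the $L^j$ blocks is a Riemann sum for $\int_0^1|h'|^{2k}$, and its error contributes $O(L^{-j\kappa})$. Both bounds are summable by \eqref{exp}. Thus $\E[V_0\mathcal E_h]\to g\,\mathcal I(h)$.
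\end{proof}

\begin{remark}
For $M=1$ the counterterm is, up to an additive constant, $v\lambda_1^N$ times the Dirichlet energy of the piecewise linear interpolation of $B$ on the leaves. By Proposition \ref{tune} this coefficient is of order $\sum_{j<N}L^{j(H(d+2)-3)}$, so it diverges.

If $d=2$ and $1/\eta<2M+2$, the term $k=M$ in $\mathcal I$ is finite by itself. In these cases the divergent terms form a polynomial with negative leading coefficient. The term $k=M$ is an additional local interaction of order $g$ which makes the weight integrable.
\end{remark}

We return to the Mittag-Leffler measures $\mu_\beta$, $0<\beta<1$. Under $\mu_\beta$ the $\R^d$-valued generalized grey Brownian motion $B^{2H,\beta}$ has the law of $\sqrt\Sigma\,B$, where $\Sigma$ is independent of $B$ and has the $M$-Wright density $M_\beta$ \cite{MP08,GJRS15}. By the ergodic theorem $\Sigma$ is a function of the path. Since $\cL_N(\sqrt\Sigma B)=\Sigma^{-d/2}\cL_N(B)$, the divergences depend on $\Sigma$. We therefore let the counterterm and the normalization depend on it too.

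Let $\rho_N(g,\cdot)$ be the density of $\nu_{g,N}$. The regularized grey polymer measure is
\[
\rho_N\bigl(g\Sigma^{-d/2},\Sigma^{-1/2}B^{2H,\beta}\bigr)\,\rmd\mu_\beta .
\]
Its interaction term is exactly $g\cL_N(B^{2H,\beta})$.

\begin{corollary}\label{grey}
Let $d,H,L$ be as in Theorem \ref{main}, $0<\beta<1$ and $g>0$. The laws of $B^{2H,\beta}$ under the regularized grey polymer measures converge weakly to
\[
\int_0^\infty\nu_{gs^{-d/2}}\bigl(\sqrt s\,B\in\cdot\,\bigr)\,M_\beta(s)\,\rmd s .
\]
\end{corollary}
\begin{proof}
Condition on $\Sigma=s$, apply Theorem \ref{main} with coupling constant $gs^{-d/2}$, and use dominated convergence.
\end{proof}

\section*{Outlook}
\noindent At the excluded values of $H$ the divergent terms again form a polynomial with negative leading coefficient. The next Wick power, which would stabilize it, is exactly marginal, and our method gives no result. We have also not shown that other regularizations, or other values of $L$, lead to the same measures after a finite change of the counterterm. We expect $\nu_g$ to be singular with respect to the law of $B$, as Westwater's measure is with respect to Wiener measure.

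\appendix
\section{Gaussian estimates}
\noindent In this appendix the constants depend only on $d$ and $H$. We use Nelson's hypercontractivity theorem \cite[Chapter 5]{Ja97}. It states that the second quantization of a contraction $T$ between Gaussian Hilbert spaces satisfies
\begin{equation}\label{nelson}
\|\Gamma(T)F\|_q\le\|F\|_{1+\|T\|^2(q-1)},\qquad q\ge1 .
\end{equation}
Conditional expectations are the second quantizations of orthogonal projections.

Let $J$ be a child of $I$, rescaled to $[0,1]$. For a signed measure $\mu$ on $J$ of mass zero let $Q_I(\mu)$ be the variance of one component of $\E[\phi_J(\mu)|\cG_I]$.

\begin{lemma}\label{cov}
We have $\mu(h)^2\le C\|h\|_{C^3}^2Q(\mu)$, so that $C^3$-functions are Cameron-Martin shifts of the background. If $n=n_J\ge1$, then
\[
Q_I(\mu)\le Cn^{-2\eta}\bigl(\mu(\ell)^2+n^{-2}Q(\mu)\bigr).
\]
\end{lemma}
\begin{proof}
The Fourier transform $\hat\psi(z)$ is a multiple of $z^{-3}\sin(2z/3)\sin^2(z/6)$. Hence $\int_u^\infty z^{2H}|\hat\psi(z)|^2\rmd z\asymp(1+u)^{2H-5}$. By Plancherel's theorem the noise with $a>r$ contributes a variance comparable to
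\[
\int|\hat\mu(z)|^2|z|^{-1-2H}(1+r|z|)^{2H-5}\,\rmd z .
\]
The noise with $a>1$ lies outside the tent of $J$. So $Q(\mu)\ge c\|\mu\|_{H^{-3}}^2$, which is the first claim.

Noise outside the tent of $I$ affects $J$ only if $a\ge n/2$. Take $r=n/2$. The region $|z|\ge1$ gives at most $Cn^{2H-5}Q(\mu)$. For $|z|\le1$ apply the first claim to $e^{izt}-1-izt$. It gives $|\hat\mu(z)|^2\le Cz^2\mu(\ell)^2+Cz^4Q(\mu)$. The two resulting integrals are $O(n^{2H-2})$ and $O(n^{2H-4})$.
\end{proof}

\begin{lemma}\label{contr}
There is $n_0\ge3$ such that for $n=n_J\ge n_0$
\begin{equation}\label{inner}
Q_I(\mu)\le\tfrac1{16}\bigl(\mu(\ell)^2+n^{-2}Q(\mu)\bigr),
\end{equation}
and \eqref{hyp} holds. For centered $O(d)$-invariant $F$ we also have
\[
\|\E[F_J|\cG_I]\|_2\le C\bigl(n^{-(2M+2)\eta}+n^{-1-\eta}\bigr)\|F\|_{4/3}+C|m(F)| .
\]
Summation over the inner children gives \eqref{con}.
\end{lemma}
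\begin{proof}
Lemma \ref{cov} gives \eqref{inner}. The conditional expectation is $\Gamma(T)$, where $T\phi_J(\mu)=\E[\phi_J(\mu)|\cG_I]$. As $\|T\|\le1/2$, \eqref{hyp} follows from \eqref{nelson}.

Let $\zeta$ be the standard normal vector in the first chaos of $\phi_J$ whose covariance with $\phi_J(\mu)$ is proportional to $\mu(\ell)$. Let $P$ be the projection onto the span of its components. By Lemma \ref{cov},
\[
\|T\|\le Cn^{-\eta},\qquad\|T(1-P)\|\le Cn^{-1-\eta}.
\]
Write $\Gamma(T)F=\Gamma(2T)F'$ with $F'=\Gamma(1/2)F$, so that $\|F'\|_2\le\|F\|_{4/3}$. Only even chaoses occur. Those of order at least $2M+2$ contribute at most $Cn^{-(2M+2)\eta}\|F'\|_2$.

In the chaos of order $2k\le2M$, the component in the range of $P^{\otimes2k}$ is an invariant Hermite polynomial in $\zeta$. It is therefore a fixed multiple of $m_k(F)h_k(\zeta)$. On the orthogonal complement $T^{\otimes2k}$ agrees with $T^{\otimes2k}-(TP)^{\otimes2k}$, which has norm at most $Cn^{-1-\eta}$.
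\end{proof}

\begin{lemma}\label{lnd}
The limits $\alpha(A,A')$ exist in $L^2$. Let $J\subset I$ be blocks. For $l=1,\dots,r$ let $A_l,A_l'\subset I$ be intervals separated by a point $c_l$. Then
\[
\E\Bigl[\prod_l\alpha(A_l,A_l')\Bigm|\cG_I,\phi_J\Bigr]\le\int\prod_lC\bigl(\operatorname{dist}(s_l,S_l)\operatorname{dist}(t_l,S_l)\bigr)^{-Hd/2}\rmd s_l\,\rmd t_l ,
\]
with $(s_l,t_l)\in A_l\times A_l'$. The set $S_l$ has at most $Cl$ points. It is determined by $I$, $c_l$, the level of $J$ and the points $s_i,t_i$ with $i<l$. Moreover, for intervals $A$ and finite sets $S$,
\begin{equation}\label{int}
\int_A\operatorname{dist}(s,S)^{-Hd/2}\,\rmd s\le C\,\#S\,|A|^{\kappa/2}.
\end{equation}
\end{lemma}
\begin{proof}
The bound \eqref{int} holds because $Hd<2$. Let $S_l^0$ consist of $\partial I$, $c_l$ and the earlier points. To obtain $S_l$, add all multiples of $|J|$ within distance $101|J|$ of $S^0_l$. Let $t$ be $s_l$ or $t_l$. Put $\rho=\operatorname{dist}(t,S_l^0)$ if this is at least $100|J|$, and $\rho=\operatorname{dist}(t,S_l)$ otherwise.

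Suppose first that no endpoint of $J$ is within $\rho/100$ of $t$. Consider the noise with $\rho/400\le a\le\rho/200$ and $|y-t|\le a/3$. Each interval $[y-a,y+a]$ then lies inside $J$ or misses $J$.

In the remaining case $\rho\ge100|J|$, by the definition of $S_l$. Consider the noise with $\rho/4\le a\le\rho/2$ and $|y-t|\le\rho/100$. Now $\psi((\cdot-y)/a)$ is constant on $J$.

In both cases this noise is independent of $\cG_I$, of $\phi_J$ and of the earlier increments. It contributes a variance at least $c\rho^{2H}$ to each component of $B_{t_l}-B_{s_l}$. The conditional variance of this increment is therefore at least
\[
c\,\bigl(\operatorname{dist}(s_l,S_l)\operatorname{dist}(t_l,S_l)\bigr)^H .
\]
This bounds the joint conditional density of the $r$ increments, and proves the estimate with Gaussian kernels in place of $\delta$.

For kernels of variances $\tau,\tau'$ the mixed second moment is the integral of $(2\pi)^{-d}\det(\mathrm{Cov}+\operatorname{diag}(\tau,\tau'))^{-d/2}$. It increases as $\tau,\tau'\to0$, and it is bounded by the case $r=2$. So the limits exist in $L^2$, and Fatou's lemma gives the estimate for them.
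\end{proof}

\end{document}
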